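\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{corE}{Corollary E}
\newtheorem*{thmF}{Theorem F}
\newtheorem*{thmG}{Theorem G}
\newtheorem*{quesH}{Question H}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\dH}{\mathrm{dH}}
\newcommand{\bH}{\overline{\mathrm{H}}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\euP}{\mathscr{P}}
\newcommand{\euB}{\mathscr{B}}
\newcommand{\euS}{\mathscr{S}}
\newcommand{\euV}{\mathscr{V}}
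\newcommand{\euE}{\mathscr{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{abstract}
It is proved that every unimodular hyperbolic totally disconnected locally compact (= t.d.l.c.) group is strongly accessible over its compact and two-ended open subgroups (cf.~Thm.~B and Cor.~C). For discrete groups this is Swarup's conjecture, which was known for hyperbolic groups that are virtually without $2$-torsion. The proof rests on a uniform bound for the number of pieces of a hierarchy on which a compactly supported cohomology class can be non-zero (cf.~Thm.~G). We also extend Linnell's accessibility theorem to t.d.l.c.~groups, answering a question of Castellano, Marchionna and Weigel (cf.~Thm.~F).
\end{abstract}

\title[Strong accessibility of unimodular hyperbolic groups]{Unimodular hyperbolic totally disconnected\\ locally compact groups are strongly accessible}
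\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
A finitely generated group is accessible if it is the fundamental group of a finite graph of groups with finite edge-groups and with vertex-groups that have at most one end. M.~Dunwoody~\cite{Du} proved that finitely presented groups are accessible. The one-ended vertex-groups may go on to split over two-ended subgroups, and the vertex-groups of those splittings may again have more than one end. G.~A.~Swarup conjectured that, for a hyperbolic group, alternating between the two kinds of decomposition always comes to an end (cf.~\cite{Be}). This property is called \emph{strong accessibility}. The best result known to us is due to L.~Louder and N.~Touikan~\cite{LT}, who build on an approach of T.~Delzant and L.~Potyagailo~\cite{DP}.

\begin{thmA}[L.~Louder and N.~Touikan, 2017]
A discrete hyperbolic group which has a finite-index subgroup without elements of order two is strongly accessible.
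\end{thmA}

In their method every edge-group becomes a cone point of a $2$-complex, which must later be sent to a vertex or an end of another tree. An infinite dihedral group need not fix either, and this is why $2$-torsion is excluded. All hyperbolic groups are virtually torsion-free if, and only if, all are residually finite~\cite{KW}, and a hyperbolic group which is not residually finite has recently been announced~\cite{OA1}.

The aim of this paper is to prove the conjecture in full, and for a larger class of groups. We work in the setting in which I.~Castellano, B.~Marchionna and Th.~Weigel~\cite{CMW} study accessibility: unimodular t.d.l.c.~groups, with rational discrete cohomology and Haar measure as the main tools.

A compactly generated t.d.l.c.~group is \emph{hyperbolic} if its Cayley--Abels graphs are Gromov hyperbolic. We call it \emph{elementary} if it is compact or two-ended. An \emph{elementary splitting} is a decomposition as a finite graph of groups with open vertex-groups and elementary open edge-groups. It is \emph{trivial} if the group fixes a vertex of the Bass--Serre tree. A \emph{hierarchy} for $G$ is obtained by choosing an elementary splitting of $G$, then one of each vertex-group, and so on indefinitely (cf.~\S\ref{ss:hier}). The groups reached after $i$ steps have \emph{level} $i$.

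\begin{thmB}[cf.~\S\ref{ss:proofB}]
Let $G$ be a unimodular hyperbolic t.d.l.c.~group. For every hierarchy for $G$ there is an integer $N$ such that the splitting of every one-ended group of level at least $N$ is trivial.
\end{thmB}

No assumption is made on torsion, on dimension, or on the choice of the splittings. A splitting is \emph{terminal} if its edge-groups are compact and its vertex-groups have at most one end. A compactly generated t.d.l.c.~group is \emph{accessible} if it has a terminal splitting.

\begin{corC}[cf.~\S\ref{ss:appl}]
Let $G$ be a unimodular hyperbolic t.d.l.c.~group. Starting from $G$, decompose each group with more than one end by a terminal splitting, and each one-ended group by a non-trivial elementary splitting whenever it has one. After finitely many steps, every remaining group is either compact, or one-ended without a non-trivial elementary splitting.

In particular, Swarup's conjecture holds for all discrete hyperbolic groups.
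\end{corC}

Several theorems on hyperbolic groups exclude $2$-torsion only because Theorem~A does. The next two results were obtained for groups without $2$-torsion by M.~Carrasco and J.~Mackay~\cite{CM} and by P.~Ha\"issinsky~\cite{Ha}, respectively.

\begin{corD}
Let $G$ be a discrete hyperbolic group which is not virtually free. The Ahlfors regular conformal dimension of $\partial G$ equals $1$ if, and only if, $G$ has a finite hierarchy ending in finite groups and virtually cocompact Fuchsian groups.
\end{corD}

\begin{corE}
Let $G$ be a discrete hyperbolic group whose boundary is homeomorphic to a proper subset of the $2$-sphere. If $\partial G$ contains no Sierpi\'nski carpet, or if Cannon's conjecture holds, then $G$ is virtually a convex cocompact Kleinian group.
\end{corE}

A proof of Cannon's conjecture has been announced in~\cite{OA2}. Nothing else in this paper depends on it.

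A t.d.l.c.~group is \emph{$\CO$-bounded} if the Haar measures of its compact open subgroups are bounded. P.~A.~Linnell~\cite{Li} proved that finitely generated discrete groups with this property are accessible. The main theorem of~\cite{CMW} gives the same conclusion for t.d.l.c.~groups of rational discrete cohomological dimension at most one, and \cite[Question~F]{CMW} asks whether the restriction on the dimension is needed. It is not.

\begin{thmF}[cf.~\S\ref{ss:linnell}]
Every compactly generated $\CO$-bounded t.d.l.c.~group is accessible.
\end{thmF}

The key to Theorem~B is the following finiteness property. The \emph{pieces} of level $i$ are the left cosets of the groups of level $i$. A compactly supported cohomology class of a Rips complex $X$ of $G$ can be restricted to every piece.

\begin{thmG}[cf.~\S\ref{ss:proofG}]
Let $G$ be a unimodular hyperbolic t.d.l.c.~group, let $k\geq 2$, and let $c\in H^k_c(X,\Q)$. There is a number $n(c)$ such that, in each level of each hierarchy for $G$, the class $c$ is non-zero on at most $n(c)$ pieces.
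\end{thmG}

Its proof combines ideas with earlier sources. That a triangle survives in at most one vertex-group of a splitting is the starting point of~\cite{DP,LT}. We replace their cone points by a random collapse, which needs only the amenability of the edge-groups. This is modelled on Gromov's additivity of simplicial volume (cf.~\cite{Gr,BBF}). That a simplex in a hyperbolic group has bounded area goes back to I.~Mineyev~\cite{Mi}, and N.~Lazarovich~\cite{La} used it to bound covolumes by numbers of simplices. We need a probabilistic form of it, obtained from a standard random partition (cf.~\cite{CKR}). Theorem~B is then deduced by a descending induction on the cohomological degree.

Unimodularity is essential to our proof of Theorem~G, and we leave the following open.

\begin{quesH}
Are non-unimodular hyperbolic t.d.l.c.~groups strongly accessible?
\end{quesH}

\subsection*{Organisation}
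Section~\ref{s:prel} collects the cohomological background and fixes the notation for hierarchies. Section~\ref{s:vol} constructs the random collapses, and Section~\ref{s:supp} proves Theorem~G. Section~\ref{s:strong} proves Theorem~B. Section~\ref{s:acc} contains the proof of Theorem~F, which uses only \S\ref{ss:mtp}, and the proofs of the corollaries.

\subsection*{Conventions}
Modules are discrete and rational, and simplicial chains are oriented and rational. Groups act on trees without inversions. An $H$-set or an $H$-complex is \emph{$H$-finite} if it has finitely many orbits of points or simplices. The set of $k$-simplices of a complex $K$ is denoted by $\euS_k(K)$.

\section{Rational discrete cohomology: preliminaries}\label{s:prel}

\subsection{Elementary splittings}
We write $\dH^k(H,M)$ for the rational discrete cohomology of a t.d.l.c.~group $H$ (cf.~\cite{CW}). Modules induced from compact open subgroups are projective. Restriction to, and induction from, an open subgroup preserve projectives.

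A two-ended t.d.l.c.~group acts properly and cocompactly on a simplicial line (cf.~\cite{Co}). So an open subgroup $E$ of an elementary group acts on a point or a line with compact open stabilisers. Tensoring the chain complex of this space with an arbitrary module gives a projective resolution of that module of length at most one. This proves the following.

\begin{fact}\label{f:elem}
Let $E$ be an open subgroup of an elementary group. Then $\dH^k(E,-)=0$ for $k\geq2$, and every submodule of a projective $E$-module is projective.
\end{fact}

Hence, if $T$ is the tree of an elementary splitting of $H$, the Mayer--Vietoris sequence (cf.~\cite[Proposition~5.4]{CW}) shows that
\begin{equation}\label{eq:MV}
\dH^k(H,M)\longrightarrow\bigoplus_{u\in H\backslash\euV(T)}\dH^k(H_u,M)\quad\text{is onto for }k\geq2.
\end{equation}

The next fact is well known for discrete groups (cf.~\cite{Bo}).

\begin{fact}\label{f:qc}
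The vertex-groups of an elementary splitting of a hyperbolic t.d.l.c.~group $H$ are hyperbolic.
\end{fact}
\begin{proof}
Let $u$ be a vertex of the tree $T$. Choose a compact open subgroup $O\leq H_u$ and a Cayley--Abels graph with vertex set $H/O$. Put $\phi(hO)=hu$ and $F=\phi^{-1}(u)$. For an edge $e$ of $T$ at $u$, let $F_e$ be the set of edges $xy$ of the graph for which $[\phi x,\phi y]$ contains $e$. This set is $H_e$-finite. The group $H_e$ is compact or contains a cocompact infinite cyclic subgroup, whose orbits are quasi-geodesics (cf.~\cite{BMW}). So $F_e$ is quasi-convex and lies at bounded distance from $F$. The constants are uniform, as there are finitely many $H_u$-orbits of edges at $u$.

Let $x\notin F$ lie on a geodesic with endpoints in $F$, and let $e$ be the first edge of $[u,\phi x]$. The geodesic meets $F_e$ both before and after $x$, so $x$ is uniformly close to $F$. Thus the orbit $F$ of $H_u$ is quasi-convex, and the claim follows.
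\end{proof}

\subsection{Coordinates of a cohomology class}
For a hyperbolic t.d.l.c.~group $H$, let $X(H)$ be a contractible Rips complex of a Cayley--Abels graph. It is locally finite and $H$-finite, with compact open stabilisers. So $C_*(X(H))$ is a finite projective resolution of $\Q$. Put
$$D^k(H)=H^k_c(X(H),\Q).$$
If $H$ is one-ended, then $D^1(H)=0$.

Let $H'\leq H$ be open and hyperbolic. There is an augmentation-preserving $H'$-chain map $C_*(X(H'))\to C_*(X(H))$, unique up to equivariant homotopy. It induces a \emph{restriction} $D^k(H)\to D^k(H')$. Restriction is transitive and compatible with conjugation. The image of the chain map lies in an $H'$-finite subcomplex $K$, so
\begin{equation}\label{eq:factor}
\text{the restriction factors through }H^k_c(K,\Q).
\end{equation}

A module is \emph{monomial} if it has a basis $S$ which is permuted up to sign, with compact stabilisers.

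\begin{fact}\label{f:coord}
Let $H$ be hyperbolic and let $M$ be monomial with basis $S$. A class $\xi\in\dH^k(H,M)$ is the same as a family $(\xi_s)_{s\in S}$ in $D^k(H)$ which vanishes outside finitely many orbits and satisfies $h\xi_s=\pm\xi_{s'}$ whenever $hs=\pm s'$. This correspondence commutes with restriction.
\end{fact}
\begin{proof}
Taking coefficients identifies the $H$-maps $C_k(X(H))\to M$ with such families of finitely supported cochains. On each orbit, a family is determined by one cochain on which a compact open subgroup acts by a given sign. Over $\Q$, taking such a component is exact.
\end{proof}

We call the $\xi_s$ the \emph{coordinates} of $\xi$. In particular,
\begin{equation}\label{eq:oneend}
\dH^1(H,M)=0\quad\text{if $H$ is one-ended and $M$ is monomial.}
\end{equation}

\subsection{Hierarchies}\label{ss:hier}
From now until the end of Section~\ref{s:strong}, $G$ is a unimodular hyperbolic t.d.l.c.~group with Haar measure $\mu$. We fix a Cayley--Abels graph with vertex set $V$, metric $d$ and base vertex $o$. We put $X=X(G)$ and $D^k=D^k(G)$, and let $d_0$ be the Rips parameter.

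\begin{defn}
A \emph{hierarchy} for $G$ is a sequence of $G$-sets and $G$-maps
$$\{*\}=\euP_0\longleftarrow\euP_1\longleftarrow\euP_2\longleftarrow\cdots$$
in which the fibre over each $Y\in\euP_i$ is, equivariantly, the vertex set of the tree $T_Y$ of an elementary splitting of the stabiliser $G_Y$. The tree may be a point. The elements of $\euP_i$ are the \emph{pieces} of level $i$. A \emph{branch} is an element $\beta=(\beta_i)$ of $\euB=\varprojlim\euP_i$.
\end{defn}

Each $\euP_i$ is $G$-finite. Each $G_Y$ is open, hence unimodular, and is hyperbolic by Fact~\ref{f:qc}. We write $c|_Y$ for the restriction of $c\in D^k$ to $D^k(G_Y)$.

\begin{fact}\label{f:hier}
\begin{itemize}
\item[(a)] If $Y\neq Y'$ have the same level, then $G_Y\cap G_{Y'}$ is an open subgroup of an elementary group.
\item[(b)] Every compact subgroup of $G$ fixes a branch.
\end{itemize}
\end{fact}
\begin{proof}
For (a), let $Y''$ be the last common ancestor of $Y$ and $Y'$. The intersection fixes two distinct vertices of $T_{Y''}$, and so it fixes an edge. For (b), choose a fixed vertex in one tree after another.
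\end{proof}

\section{Covolumes and random collapses}\label{s:vol}

\subsection{Mass transport}\label{ss:mtp}
Let $H$ be any unimodular t.d.l.c.~group, and let $S$ be an $H$-set with compact open stabilisers. For an invariant function $f\colon S\to[0,\infty]$ put
$$\int_{H\backslash S}f=\sum_{s\in H\backslash S}\frac{f(s)}{\mu(H_s)},\qquad \vol(H\backslash S)=\int_{H\backslash S}1.$$
By unimodularity, this does not depend on the chosen representatives. Open subgroups carry the restriction of $\mu$. If $p\colon S\to S'$ is an $H$-map to a set with open stabilisers, then sorting the orbits gives
\begin{equation}\label{eq:unfold}
\int_{H\backslash S}f=\sum_{u\in H\backslash S'}\int_{H_u\backslash p^{-1}(u)}f .
\end{equation}
If the stabilisers in $S'$ are also compact, the orbit--stabiliser formula turns this into
\begin{equation}\label{eq:push}
\int_{H\backslash S}f=\int_{H\backslash S'}\ \sum_{p(s)=u}f(s).
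\end{equation}
Applying \eqref{eq:push} to the two projections of a product gives the \emph{mass transport principle} (cf.~\cite[Ch.~8]{LP}). Namely, for invariant $F\geq0$ on $S\times S'$,
\begin{equation}\label{eq:mtp}
\int_{H\backslash S}\sum_{s'}F(s,s')=\int_{H\backslash S'}\sum_{s}F(s,s').
\end{equation}

\subsection{Collapsing along a splitting}
Fix $k\geq2$.

\begin{defn}
Let $H\leq G$ be open and let $K\subseteq X$ be an $H$-finite subcomplex. A \emph{random displacement} of $(H,K)$ is a random map $\rho\colon\euS_0(K)\to V$ such that $h\rho h^{-1}$ has the same law as $\rho$ for all $h\in H$, and $d(x,\rho x)$ is bounded by a deterministic constant. Its \emph{mass} is
$$m(\rho)=\int_{H\backslash\euS_k(K)}\Prob(\rho\text{ is injective on }\sigma).$$
\end{defn}

\begin{lem}\label{l:folner}
Let $E\leq G$ be an elementary open subgroup, let $\Omega\subseteq V$ be $E$-finite, and let $R,\eps>0$. There is a random map $\pi\colon\Omega\to\Omega$, with $E$-invariant law and uniformly bounded displacement, such that $\Prob(\pi x\neq\pi y)\leq\eps$ whenever $d(x,y)\leq R$.
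\end{lem}
\begin{proof}
If $E$ is compact, then $\Omega$ is finite, and we send all of it to one uniformly chosen point.

Otherwise $E$ acts properly and cocompactly by isometries on $\R$. Compact subgroups fix points, so there is an equivariant map $h\colon\Omega\to\R$. Both actions are proper and cocompact. Hence there is $\ell$ such that $|hx-hy|\leq\ell$ whenever $d(x,y)\leq R$, and the preimages of intervals of any fixed length are finite and of bounded diameter. Let $n\geq\ell/\eps$, and cut $\R$ at the points of $t+n\Z$, where $t$ is uniform in $[0,n)$. The law of this partition is invariant under all isometries, including reflections. Independently for each interval, send its preimage to one uniformly chosen point of that preimage.
\end{proof}

\begin{lem}\label{l:split}
Let $T$ be the tree of an elementary splitting of an open subgroup $H\leq G$. For $u$ in a set of representatives of $H\backslash\euV(T)$, let $K_u\subseteq X$ be an $H_u$-finite subcomplex, and put $K=H\cdot\bigcup_uK_u$. For every random displacement $\rho$ of $(H,K)$ and every $\eps>0$, there are random displacements $\rho_u$ of $(H_u,K_u)$ with
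$$\sum_u m(\rho_u)\leq m(\rho)+\eps.$$
\end{lem}
\begin{proof}
Let $L$ bound the displacement of $\rho$. Choose an $H$-map $\phi\colon V\to\euV(T)$, which exists because the stabilisers in $V$ are compact.

Fix $u$, and let $\Omega\subseteq V$ be the $L$-neighbourhood of $\euS_0(K_u)$. It is $H_u$-finite. For an edge $e$ at $u$, let $\Omega_e$ be the set of $x\in\Omega$ such that $[u,\phi x]$ begins with $e$. An element of $H_u$ which maps a point of $\Omega_e$ into $\Omega_e$ fixes $e$. So $\Omega_e$ is $H_e$-finite.

Apply Lemma~\ref{l:folner} to $H_e$ and $\Omega_e$, with $R=d_0+2L$ and a small $\eps'$, for one edge $e$ in each $H_u$-orbit. Transport the laws to the other edges. Choose the maps $\pi_e$ independently of each other and of $\rho$. Let $\pi\colon\Omega\to\Omega$ be $\pi_e$ on $\Omega_e$ and the identity on $\Omega\cap\phi^{-1}(u)$. Then $\rho_u=\pi\rho$ is a random displacement of $(H_u,K_u)$.

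For $\sigma\in\euS_k(K)$ and any vertex $v$ of $T$, let $f(\sigma,v)$ be the probability that $\rho$ is injective on $\sigma$ and that no two points of $\rho(\sigma)$ are sent by $\phi$ into the same component of $T\setminus\{v\}$. Two points of $\rho(\sigma)$ which lie in the same $\Omega_e$ remain distinct under $\pi$ with probability at most $\eps'$. Therefore
$$m(\rho_u)\leq\int_{H_u\backslash\euS_k(K)}f(\sigma,u)+\binom{k+1}{2}\eps'\vol(H_u\backslash\euS_k(K_u)).$$
Since $k\geq2$, for given $\rho$ at most one vertex $v$ satisfies the condition defining $f$: it must be the median of the images of any three vertices of $\sigma$. By \eqref{eq:unfold} and \eqref{eq:push}, applied to $\euS_k(K)\times\euV(T)$,
$$\sum_u\int_{H_u\backslash\euS_k(K)}f(\sigma,u)=\int_{H\backslash\euS_k(K)}\ \sum_{v\in\euV(T)}f(\sigma,v)\leq m(\rho).$$
It remains to take $\eps'$ small enough.
\end{proof}

\begin{prop}\label{p:collapse}
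Consider a level $i$ of a hierarchy for $G$. For $Y$ in a set of representatives of $G\backslash\euP_i$, let $K_Y\subseteq X$ be a $G_Y$-finite subcomplex. For every $\eps>0$ there are random displacements $\rho_Y$ of $(G_Y,K_Y)$ with
$$\sum_Ym(\rho_Y)\leq\vol(G\backslash\euS_k(X))+\eps.$$
\end{prop}
\begin{proof}
For $i=0$ take the identity. In general, translate the representatives so that they lie over a set of representatives of level $i-1$, and combine the inductive hypothesis with Lemma~\ref{l:split}.
\end{proof}

\section{The support of a cohomology class}\label{s:supp}

\subsection{The area of a simplex}
Let $(x|y)_z$ denote the Gromov product. The function $W$ below may be thought of as the area of a simplex near a point.

\begin{lem}\label{l:area}
Let $k\geq2$ and $c\in D^k$. There are a constant $C$ and a $G$-invariant function $W\colon V\times V^{k+1}\to[0,\infty)$, symmetric in the last $k+1$ variables, with the following properties.
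\begin{itemize}
\item[(a)] $W(y,\tau)=0$ if $\tau$ has a repeated entry, and $\sum_{y\in V}W(y,\tau)\leq C$ for every $\tau$.
\item[(b)] Let $K\subseteq X$ be a subcomplex such that $c$ is non-zero in $H^k_c(K,\Q)$. Then every map $\rho\colon\euS_0(K)\to V$ of bounded displacement satisfies
$$\sum_{\sigma\in\euS_k(K)}W(o,\rho\sigma)\geq1.$$
\end{itemize}
\end{lem}
\begin{proof}
\emph{Extending the cocycle.} Represent $c$ by a finitely supported cocycle, also denoted by $c$. Let $\Delta$ be the full simplex on $V$, and let the \emph{hull} of a simplex of $\Delta$ be the union of the geodesics between its vertices. The usual contraction of the Rips complex moves vertices along geodesics towards a base vertex (cf.~\cite[III.$\Gamma$.3.23]{BH}). So a cycle of $X$ supported near a hull bounds a chain in a neighbourhood of that hull which is larger only by a uniform amount.

By induction on the degree, we obtain a chain map $s\colon C_*(\Delta)\to C_*(X)$ in degrees at most $k+1$. It is the identity on $C_*(X)$, and $s(\tau)$ is supported uniformly close to the hull of $\tau$. The cocycle $\hat c=c\circ s$ extends $c$ and vanishes on simplices whose hull is far from $o$. It also vanishes on tuples with a repeated entry, which we regard as zero chains.

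For small $a>0$ there are $\lambda\geq1$ and a metric $d_o$ on $V$ with
$$\lambda^{-1}e^{-a(x|y)_o}\leq d_o(x,y)\leq\lambda e^{-a(x|y)_o}\qquad(x\neq y).$$
It is given by the chain construction of visual metrics (cf.~\cite[III.H.3.21]{BH}), and it is totally bounded because the graph is locally finite. Choose $\vartheta>0$ such that $\hat c$ vanishes on all tuples of $d_o$-diameter at most $5\vartheta$.

\emph{A random rounding.} Choose $z_1,\dots,z_q\in V$ such that every vertex is within $d_o$-distance $\vartheta$ of one of them. Let $t$ be uniform in $[\vartheta,2\vartheta]$, and let $\kappa(x)$ be the first $z_j$ with $d_o(x,z_j)\leq t$. Then $d_o(x,\kappa x)\leq2\vartheta$. If $\kappa x\neq\kappa y$, then $t$ lies between $d_o(x,z_j)$ and $d_o(y,z_j)$ for some $j$. Hence
\begin{equation}\label{eq:round}
\Prob(\kappa x\neq\kappa y)\leq q\,d_o(x,y)/\vartheta.
\end{equation}
Choose $r$ with $\lambda e^{-ar}\leq\vartheta$. If $\tau=(\tau_0,\dots,\tau_k)$ has distinct entries and $\min_{i\neq j}(\tau_i|\tau_j)_y\leq r$, put
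$$W(y,\tau)=\frac{\lambda q}{\vartheta}\exp\Big(-a\max_{i\neq j}(\tau_i|\tau_j)_y\Big).$$
In all other cases put $W(y,\tau)=0$. We claim that
\begin{equation}\label{eq:Wbound}
\Prob(\hat c(\kappa\tau)\neq0)\leq W(o,\tau).
\end{equation}
Indeed, if all the products $(\tau_i|\tau_j)_o$ exceed $r$, then $\kappa\tau$ has $d_o$-diameter at most $5\vartheta$. In any case $\hat c(\kappa\tau)\neq0$ forces the entries of $\kappa\tau$ to be distinct, so \eqref{eq:round} applies to every pair of entries.

\emph{Proof of} (a). Suppose that $(\tau_i|\tau_j)_y\leq r$. Then $y$ is within a uniform distance $r'$ of a vertex $y'$ on a fixed geodesic $[\tau_i,\tau_j]$. Since $k\geq2$, we can fix a third index $l$. Let $p$ be the point of that geodesic at distance $(\tau_j|\tau_l)_{\tau_i}$ from $\tau_i$. If $y'$ lies between $\tau_i$ and $p$, the triangle inequality gives $(\tau_j|\tau_l)_{y'}\geq d(y',p)$. Otherwise it gives $(\tau_i|\tau_l)_{y'}\geq d(y',p)$. Thus
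$$W(y,\tau)\leq\frac{\lambda q}{\vartheta}\,e^{ar'}e^{-a\,d(y',p)}.$$
Balls of radius $r'$ have bounded size. Summing over $y'$ and over the pairs $i,j$ gives a bound independent of $\tau$.

\emph{Proof of} (b). Fix a value of $\kappa$. The inclusion $C_*(K)\to C_*(\Delta)$ and the chain map induced by $\kappa\rho$ are joined by a chain homotopy $h$ such that $h(\sigma)$ has its vertices in $\sigma\cup\kappa\rho\sigma$. Since $\rho$ has bounded displacement, $\sigma\cup\rho\sigma$ has $d_o$-diameter at most $\vartheta$ for all but finitely many $\sigma$. For these $\sigma$, the set $\sigma\cup\kappa\rho\sigma$ has $d_o$-diameter at most $5\vartheta$. So the cochain $\hat c\circ h$ is finitely supported, and $(\kappa\rho)^*\hat c$ represents the class of $c$ in $H^k_c(K,\Q)$.

This class is non-zero. Hence for every $\kappa$ there is $\sigma\in\euS_k(K)$ with $\hat c(\kappa\rho\sigma)\neq0$. Now take expectations and use \eqref{eq:Wbound}.
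\end{proof}

\subsection{Proof of Theorem G}\label{ss:proofG}
Let $W$ and $C$ be given by Lemma~\ref{l:area}, and fix a level $i$ of a hierarchy. For each representative $Y$ of $G\backslash\euP_i$, choose a $G_Y$-finite subcomplex $K_Y$ as in \eqref{eq:factor}. Choose $\rho_Y$ by Proposition~\ref{p:collapse}, with $\eps=1$. Consider the $G$-set
$$S=\{(y,Y)\in V\times\euP_i\mid (gc)|_Y\neq0\text{ for some $g\in G$ with }go=y\}.$$
Let $Y$ be a representative and $(y,Y)\in S$, with $g$ as above. Then $c$ is non-zero on $g^{-1}K_Y$. Lemma~\ref{l:area}(b) and the invariance of $W$ give
$$\sum_{\sigma\in\euS_k(K_Y)}\Exp\,W(y,\rho_Y\sigma)\geq1.$$
The function $(y,\sigma)\mapsto\Exp\,W(y,\rho_Y\sigma)$ is $G_Y$-invariant. By \eqref{eq:unfold}, \eqref{eq:mtp} and Lemma~\ref{l:area}(a),
\begin{align*}
\vol(G\backslash S)&\leq\sum_Y\int_{G_Y\backslash V}\sum_\sigma\Exp\,W(y,\rho_Y\sigma)\\
&=\sum_Y\int_{G_Y\backslash\euS_k(K_Y)}\Exp\sum_yW(y,\rho_Y\sigma)\ \leq\ C\sum_Ym(\rho_Y).
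\end{align*}
On the other hand, by \eqref{eq:push}, the number of $Y\in\euP_i$ with $(o,Y)\in S$ equals $\mu(G_o)\vol(G\backslash S)$. So we may take
$$n(c)=C\,\mu(G_o)\big(\vol(G\backslash\euS_k(X))+1\big).\eqno\qed$$

\subsection{Supports}
Fix a hierarchy for $G$. For $k\geq2$, the \emph{support} of $c\in D^k$ is
$$\supp(c)=\{\beta\in\euB\mid c|_{\beta_i}\neq0\text{ for all }i\}.$$
If $c$ vanishes on a piece, then it vanishes on all descendants of that piece. Hence $\supp(c+c')\subseteq\supp(c)\cup\supp(c')$.

\begin{prop}\label{p:supp}
Let $k\geq2$ and $c\in D^k$. The set $\supp(c)$ is finite. If it is empty, then $c$ vanishes on all pieces of some level.
\end{prop}
\begin{proof}
By Theorem~G, the pieces on which $c$ is non-zero form a rooted tree with at most $n(c)$ vertices in each level. It has at most $n(c)$ infinite branches. If it has none, it is finite by K\"onig's lemma.
\end{proof}

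\section{Strong accessibility}\label{s:strong}

\subsection{Cohomology at the bottom of a hierarchy}
We keep the hierarchy fixed. For a $G$-module $M$, let $\mathrm H^k_i(M)$ be the space of families of classes $\xi_Y\in\dH^k(G_Y,M)$, $Y\in\euP_i$, which are compatible with conjugation. This is the direct sum of the spaces $\dH^k(G_Y,M)$ over a set of orbit representatives. Restriction gives maps $\mathrm H^k_i(M)\to\mathrm H^k_{i+1}(M)$, and we put
$$\bH^k(M)=\varinjlim_i\mathrm H^k_i(M).$$
Direct limits are exact, so short exact sequences of modules give long exact sequences for $\bH^*$. We write $\bar\xi$ for the image in $\bH^k(M)$ of $\xi\in\dH^k(G,M)$.

\begin{fact}\label{f:bar}
Let $k\geq2$.
\begin{itemize}
\item[(a)] The maps from $\dH^k(G,M)$ to $\mathrm H^k_i(M)$ and to $\bH^k(M)$ are onto.
\item[(b)] Let $M$ be monomial and $\xi\in\dH^k(G,M)$. Then $\bar\xi=0$ if, and only if, every coordinate of $\xi$ has empty support.
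\end{itemize}
\end{fact}
\begin{proof}
Part (a) follows by iterating \eqref{eq:MV}. Part (b) follows from Fact~\ref{f:coord} and Proposition~\ref{p:supp}, since only finitely many orbits of coordinates are non-zero.
\end{proof}

Let $Z_j$ and $B_j$ denote reduced cycles and boundaries, so that $Z_{-1}(X)=\Q$. Since $X$ is contractible, there are exact sequences
\begin{equation}\label{eq:ses}
0\longrightarrow Z_{k-1}(X)\longrightarrow C_{k-1}(X)\longrightarrow Z_{k-2}(X)\longrightarrow0\qquad(k\geq1).
\end{equation}
Put $\theta^0=1\in\dH^0(G,\Q)$. For $k\geq1$, let $\theta^k\in\dH^k(G,Z_{k-1}(X))$ be the image of $\theta^{k-1}$ under the connecting homomorphism of \eqref{eq:ses}. Then $\theta^k$ maps to zero in $\dH^k(G,C_{k-1}(X))$.

\subsection{Carriers}
We shall show that the classes $\bar\theta^k$ come from subcomplexes whose stabilisers are never split by the hierarchy.

\begin{defn}
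A \emph{carrier} consists of
\begin{itemize}
\item[(C1)] a $G$-finite $G$-set $A$ with open stabilisers;
\item[(C2)] a $G$-map $b\colon A\to\euB$;
\item[(C3)] non-empty $G_\alpha$-finite subcomplexes $K_\alpha\subseteq X$, for $\alpha\in A$, such that $K_{g\alpha}=gK_\alpha$.
\end{itemize}
We put $C_j(A)=\bigoplus_\alpha C_j(K_\alpha)$, and define $Z_j(A)$ and $B_j(A)$ in the same way. Summation maps these modules to the corresponding modules of $X$. We say that $A$ \emph{carries} $\theta^k$ if $\bar\theta^k$ lies in the image of $\bH^k(Z_{k-1}(A))\to\bH^k(Z_{k-1}(X))$.
\end{defn}

The module $C_j(A)$ is monomial. Its basis is the $G$-finite set of pairs $(\alpha,\tau)$ with $\tau\in\euS_j(K_\alpha)$, once each simplex is given an orientation. In particular, each simplex of $X$ lies in only finitely many $K_\alpha$.

A class $\eta\in\dH^k(G,Z_{k-1}(A))$ has an image in $\dH^k(G,C_{k-1}(A))$, and we denote the coordinates of this image by $\eta_{\alpha,\tau}\in D^k$. For $k\geq2$, we call $\eta$ \emph{adapted} if
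$$\supp(\eta_{\alpha,\tau})\subseteq\{b(\alpha)\}\quad\text{for all }(\alpha,\tau).$$

\begin{lem}\label{l:free}
Let $k\geq2$ and $\xi\in\dH^k(G,C_k(X))$. There are a carrier $A'$ and an adapted class in $\dH^k(G,Z_{k-1}(A'))$ whose image in $\bH^k(Z_{k-1}(X))$ is $\partial_*\bar\xi$.
\end{lem}
\begin{proof}
Let $A'$ be the set of pairs $(\sigma,\beta)$ with $\sigma\in\euS_k(X)$ and $\beta\in\supp(\xi_\sigma)$. Put $b(\sigma,\beta)=\beta$, and let $K_{(\sigma,\beta)}$ be the closed simplex $\sigma$. By Proposition~\ref{p:supp}, the set $A'$ is $G$-finite, and there is a level $i$ at which, for every $\sigma$, the branches in $\supp(\xi_\sigma)$ are pairwise distinct. So the stabiliser of $(\sigma,\beta)$ is the open subgroup $G_\sigma\cap G_{\beta_i}$, and $A'$ is a carrier.

The module $C_k(A')$ is monomial with basis $A'$. For $Y\in\euP_i$, consider the class in $\dH^k(G_Y,C_k(A'))$ whose coordinate at $(\sigma,\beta)$ is $\xi_\sigma|_Y$ if $\beta_i=Y$, and zero otherwise. It exists by Fact~\ref{f:coord}. By Fact~\ref{f:bar}(a), these classes are the restrictions of one class $\xi'\in\dH^k(G,C_k(A'))$.

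By construction, $\supp(\xi'_{\sigma,\beta})=\{\beta\}$. Moreover, $\xi_\sigma-\sum_\beta\xi'_{\sigma,\beta}$ vanishes on the pieces $\beta_i$ with $\beta\in\supp(\xi_\sigma)$, and it agrees with $\xi_\sigma$ on all other pieces of level $i$. So its support is empty. By Fact~\ref{f:bar}(b), $\xi'$ maps to $\bar\xi$. The class $\partial_*\xi'$ has the required properties.
\end{proof}

\begin{lem}\label{l:adapt}
Let $k\geq2$, and suppose that some carrier carries $\theta^k$. Then $\bar\theta^k$ is the image of an adapted class for some carrier.
\end{lem}
\begin{proof}
By Fact~\ref{f:bar}(a), there are a carrier $A$ and a class $\eta\in\dH^k(G,Z_{k-1}(A))$ which maps to $\bar\theta^k$. The coordinates of $\eta$ fall into finitely many orbits and have finite supports. So there is a level $i$ such that
\begin{equation}\label{eq:level}
\beta\in\supp(\eta_{\alpha,\tau})\ \text{ and }\ \beta_i=b(\alpha)_i\quad\Longrightarrow\quad\beta=b(\alpha).
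\end{equation}
For $Y\in\euP_i$ there is a decomposition of $G_Y$-modules $Z_{k-1}(A)=M_Y\oplus M'_Y$, where $M_Y$ is the sum of the $Z_{k-1}(K_\alpha)$ with $b(\alpha)_i=Y$, and $M'_Y$ is the sum of the others. By Fact~\ref{f:bar}(a), there is $\eta'\in\dH^k(G,Z_{k-1}(A))$ whose restriction to each $G_Y$ is the $M_Y$-component of the restriction of $\eta$. The coordinate $\eta'_{\alpha,\tau}$ agrees with $\eta_{\alpha,\tau}$ on $b(\alpha)_i$ and vanishes on the other pieces of level $i$. By \eqref{eq:level}, $\eta'$ is adapted.

The restriction of $\eta-\eta'$ to $G_Y$ has coefficients in $M'_Y$. This module is a direct sum of modules induced from the $(G_Y\cap G_\alpha)$-modules $Z_{k-1}(K_\alpha)$, where $b(\alpha)_i\neq Y$. Since $G_\alpha$ fixes $b(\alpha)_i$, the group $G_Y\cap G_\alpha$ is an open subgroup of an elementary group by Fact~\ref{f:hier}(a). Its module $Z_{k-1}(K_\alpha)$ lies in the projective module $C_{k-1}(K_\alpha)$, so it is projective by Fact~\ref{f:elem}. Hence $M'_Y$ is a projective $G_Y$-module.

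It follows that $M'_Y\to Z_{k-1}(X)$ lifts through the surjection $\partial\colon C_k(X)\to Z_{k-1}(X)$. Using Fact~\ref{f:bar}(a) once more, the image of $\eta-\eta'$ in $\bH^k(Z_{k-1}(X))$ is $\partial_*\bar\xi$ for some $\xi\in\dH^k(G,C_k(X))$. Let $A'$ and $\eta''$ be the carrier and the class given by Lemma~\ref{l:free}. Then $\eta'+\eta''$ is an adapted class for $A\sqcup A'$ which maps to $\bar\theta^k$.
\end{proof}

\begin{prop}\label{p:carry}
For every $k\geq1$, some carrier carries $\theta^k$.
\end{prop}
\begin{proof}
If $k>\dim X$, then $Z_{k-1}(X)=0$, and the empty carrier will do. We assume the claim for some $k\geq2$ and prove it for $k-1$. Let $A$ be a carrier with an adapted class $\eta$ mapping to $\bar\theta^k$, as in Lemma~\ref{l:adapt}.

First we merge the subcomplexes which belong to the same branch. For $\beta\in b(A)$ put $K_\beta=\bigcup_{b(\alpha)=\beta}K_\alpha$. The group $G_\beta$ is open, and $b^{-1}(\beta)$ is $G_\beta$-finite, so $b(A)$ is a carrier. The image of $\eta$ has the coordinates $\sum_{b(\alpha)=\beta}\eta_{\alpha,\tau}$, so it is adapted. Thus we may assume that $A\subseteq\euB$ and that $b$ is the inclusion.

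Since $\theta^k$ maps to zero in $\dH^k(G,C_{k-1}(X))$, Fact~\ref{f:bar}(b) shows that, for each $\tau\in\euS_{k-1}(X)$, the finite sum $\sum_\beta\eta_{\beta,\tau}$ has empty support. Writing one summand in terms of the sum and the other summands gives
$$\supp(\eta_{\beta,\tau})\subseteq\bigcup_{\beta'\neq\beta}\supp(\eta_{\beta',\tau})\subseteq\euB\setminus\{\beta\}.$$
As $\eta$ is adapted, all its coordinates therefore have empty support. By Fact~\ref{f:bar}(b), $\eta$ maps to zero in $\bH^k(C_{k-1}(A))$. So $\bar\eta$ is the image of a class $\zeta\in\bH^{k-1}(B_{k-2}(A))$ under the connecting homomorphism of
$$0\longrightarrow Z_{k-1}(A)\longrightarrow C_{k-1}(A)\longrightarrow B_{k-2}(A)\longrightarrow0.$$

This sequence maps to \eqref{eq:ses}. Hence the image of $\zeta$ in $\bH^{k-1}(Z_{k-2}(X))$ and the class $\bar\theta^{k-1}$ are both sent to $\bar\theta^k$ by the connecting homomorphism of \eqref{eq:ses}. Their difference comes from $\bH^{k-1}(C_{k-1}(X))$.

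Let $A''=\euS_{k-1}(X)$, with $K_\tau$ the closed simplex $\tau$. By Fact~\ref{f:hier}(b) there is a $G$-map $A''\to\euB$, which makes $A''$ a carrier. The map $\partial\colon C_{k-1}(X)\to Z_{k-2}(X)$ factors through $Z_{k-2}(A'')$. Therefore $A\sqcup A''$ carries $\theta^{k-1}$.
\end{proof}

\subsection{Proof of Theorem B}\label{ss:proofB}
By Proposition~\ref{p:carry}, some carrier $A$ carries $\theta^1$. So there is a level $N$ such that, for every piece $Y$ of level $i\geq N$, the restriction of $\theta^1$ to $H=G_Y$ is the image of a class $\eta\in\dH^1(H,Z_0(A))$.

Suppose that $H$ is one-ended. Consider the exact sequence
$$0\longrightarrow Z_0(A)\longrightarrow C_0(A)\longrightarrow\Q[A]\longrightarrow0.$$
By \eqref{eq:oneend} we have $\dH^1(H,C_0(A))=0$. So $\eta$ is the image of an $H$-invariant vector $\omega\in\Q[A]$. Since $H$ is not compact, $C_0(X)^H=0$, and therefore the restriction of $\theta^1$ to $H$ is non-zero. Hence $\omega\neq0$, and $H$ has a finite orbit in $A$.

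Thus an open subgroup $H_0$ of finite index in $H$ fixes a branch $\beta$. The group $H_0$ is one-ended, so it is not an open subgroup of an elementary group. By Fact~\ref{f:hier}(a), $\beta_i=Y$. Then $\beta_{i+1}$ is a vertex of $T_Y$ fixed by $H_0$. So $H$ has a finite orbit in $T_Y$, and it fixes a vertex. \qed

\section{Accessibility: $\CO$-bounded groups and applications}\label{s:acc}

\subsection{Proof of Theorem F}\label{ss:linnell}
In this subsection $G$ is any compactly generated unimodular t.d.l.c.~group. Let $V$ be the vertex set of a Cayley--Abels graph, and let $\vec E$ be the set of ordered pairs of adjacent vertices. If $T$ is the tree of a splitting of $G$ over compact open subgroups, let $\euE(T)$ be its set of geometric edges and $\euV_c(T)$ its set of vertices with compact stabiliser. Put
$$\chi(T)=\vol(G\backslash\euE(T))-\vol(G\backslash\euV_c(T)).$$
The next lemma is an $\ell^2$-dimension count in the spirit of~\cite{Li} and~\cite{Ga}. It takes the place of the Euler--Poincar\'e characteristic used in~\cite{CMW}.

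\begin{lem}\label{l:l2}
One has $\chi(T)\leq\vol(G\backslash\vec E)$.
\end{lem}
\begin{proof}
Orient $T$ invariantly and choose a $G$-map $\phi\colon V\to\euV(T)$. Every $\omega\in\ell^2(\euE(T))$ is the differential of a function $f$ on $\euV(T)$, which is unique up to a constant. Define
$$\Phi\colon\ell^2(\euE(T))\longrightarrow\ell^2(\euV_c(T)\sqcup\vec E)$$
by $\Phi\omega(v)=\sum_{w\sim v}(f(w)-f(v))$ and $\Phi\omega(x,y)=f(\phi y)-f(\phi x)$. This operator is equivariant. It is bounded because all three index sets are $G$-finite with compact open stabilisers.

We show that $\Phi$ is injective. If $\Phi\omega=0$, we may assume that $f$ vanishes on $\phi(V)$. Join one vertex $v$ of each orbit to $\phi(V)$ by a path $p_v$. Then $|f(gv)|$ is at most the sum of $|\omega|$ over the edges of $gp_v$. Edge stabilisers are compact, so this sum tends to zero as $g$ leaves every compact subset of $G$. Hence $f$ vanishes outside $\euV_c(T)$, and it tends to zero at infinity on $\euV_c(T)$. It is also harmonic on $\euV_c(T)$. By the maximum principle, $f=0$.

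The polar decomposition of $\Phi$ now gives an equivariant isometric embedding $J$ between the same spaces. The invariant function $F(e,s)=|\langle J\delta_e,\delta_s\rangle|^2$ satisfies $\sum_sF(e,s)=1$ and $\sum_eF(e,s)\leq1$. The claim follows from \eqref{eq:mtp}.
\end{proof}

\begin{proof}[Proof of Theorem F]
Suppose that all compact open subgroups of $G$ have measure at most $m$. The modular function is then bounded, so $G$ is unimodular (cf.~\cite{CMW}).

Start with the tree $T$ which is a point. As long as some vertex-group has more than one end, Abels' theorem splits it non-trivially as $P\ast_CQ$ or $P\ast_C$, with $C$ compact open and $P,Q$ compactly generated (cf.~\cite[Theorem~A${}^*$ and Proposition~4.1]{Ca}). The edge-groups of $T$ are compact, so they fix vertices of the new tree, and we can refine $T$ by this splitting.

The refinement adds $1/\mu(C)$ to $\chi(T)$ and subtracts $1/\mu(O)$ for each new compact vertex-group $O$. In an amalgam, such a group satisfies $\mu(O)\geq2\mu(C)$. So there are two kinds of step.
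\begin{itemize}
\item[(i)] Some new vertex-group is non-compact. Then $\chi(T)$ grows by at least $1/(2m)$, and the number of non-compact vertex-groups grows by at most one.
\item[(ii)] All new vertex-groups are compact. Then $\chi(T)$ does not decrease, and the number of non-compact vertex-groups drops by one.
\end{itemize}
By Lemma~\ref{l:l2} there are finitely many steps of the first kind, and hence finitely many of the second. The process ends with a terminal splitting.
\end{proof}

\subsection{Applications}\label{ss:appl}

\begin{proof}[Proof of Corollary C]
Every group that occurs is unimodular, and is hyperbolic by Fact~\ref{f:qc}. A compact subgroup of such a group has a finite orbit in a Cayley--Abels graph. Taking quasi-centres, it has an orbit of uniformly bounded diameter, so it is conjugate into a fixed compact set. The group is therefore $\CO$-bounded, and it has a terminal splitting by Theorem~F.

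So the procedure is well defined. It gives a hierarchy once we assign a point to each group that is not decomposed. Let $N$ be as in Theorem~B. The one-ended groups of level at least $N$ have no non-trivial elementary splitting. Moreover, every group of level $N+1$ has at most one end.
\end{proof}

In the remaining proofs $G$ is discrete. We call the groups left at the end of Corollary~C the \emph{leaves}. They are quasi-convex in $G$ by the proof of Fact~\ref{f:qc}.

\begin{proof}[Proof of Corollary D]
Suppose that a hyperbolic group which is not virtually free has an elementary splitting. By \cite[Theorem~1.1]{CM}, its conformal dimension is the maximum of $1$ and the conformal dimensions of the vertex-groups. Applying this level by level proves the ``if'' part. It also shows that, if $\partial G$ has conformal dimension $1$, then so does the boundary of each one-ended leaf. A one-ended leaf which is not virtually cocompact Fuchsian has no local cut point in its boundary~\cite{Bo}, and hence has conformal dimension greater than $1$~\cite{Ma}. So no such leaf occurs.
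\end{proof}

\begin{proof}[Proof of Corollary E]
The boundary of a one-ended leaf $H$ is a proper subset of the sphere. It has empty interior, since otherwise it would be a sphere~\cite{KB}, and so it is one-dimensional. By \cite[Theorem~4]{KK}, either $H$ is virtually cocompact Fuchsian or $\partial H$ is a Sierpi\'nski carpet.

In the second case $H$ is a quasi-convex subgroup of a hyperbolic group with boundary $S^2$, by \cite[Theorem~5]{KK}. If Cannon's conjecture holds, the latter group acts geometrically on $\mathbb H^3$. It is then virtually compact special~\cite{BW,Ag}, and so is its quasi-convex subgroup $H$.

Under either hypothesis, therefore, all leaves are virtually compact special. A hyperbolic group built from such groups by finitely many splittings over quasi-convex subgroups is virtually compact special~\cite{Wi}. So a finite-index subgroup of $G$ acts geometrically on a CAT(0) cube complex. By~\cite{Ha}, a hyperbolic group with such an action and with planar boundary other than the sphere is virtually convex cocompact Kleinian.
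\end{proof}

\end{document}
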